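\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cyc}[1]{\langle #1\rangle}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Nonvanishing and growth of top weight cohomology]{Nonvanishing and growth of the top weight cohomology of $\cM_{g,n}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

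\begin{document}

\begin{abstract}
We prove that all but finitely many of the moduli spaces $\cM_{g,n}$ have nonzero top weight rational cohomology. Equivalently, only finitely many tropical moduli spaces $\Delta_{g,n}$ are rationally acyclic. For $n\ge2$ the dimension grows superexponentially in $g+n$, uniformly in the two parameters. For every genus and every $n\ge5$ we construct nonzero classes in the lowest possible degree $3g-3+n$. They span a space of dimension at least $(n-2)!/24$ when $n\ge 8$.
\end{abstract}

\maketitle

\section{Introduction}

We begin by recalling the objects involved. For $2g-2+n>0$, let $\cM_{g,n}$ be the moduli stack of smooth complex curves of genus $g$ with $n$ marked points, and let $d=3g-3+n$ be its dimension. The weights on its cohomology are at most $2d$. The top graded piece is computed by the space $\Delta_{g,n}$ of stable tropical curves of volume one: by \cite{CGP21,CGP22} there are $S_n$-equivariant isomorphisms
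\begin{equation}\label{eq:comparison}
\Gr^W_{2d}H^{2d-i}(\cM_{g,n};\Q)\cong\widetilde H_{i-1}(\Delta_{g,n};\Q).
\end{equation}
Since $\Delta_{g,n}$ has dimension $d-1$, top weight cohomology occurs only in degrees $\ge d$. Put
\[
b(g,n)=\dim\Gr^W_{2d}H^*(\cM_{g,n};\Q).
\]

This number is not monotone in either variable. For example, $b(2,2)$, $b(3,1)$ and $b(3,0)$ are positive, whereas $b(2,3)=b(3,2)=b(4,0)=0$; see \cite{Cha22} and the tables in \cite{CGP22}. In this paper we show that such vanishing happens only finitely often.

\begin{thm}\label{thm:growth}
We have $b(g,n)\to\infty$ as $g+n\to\infty$. In particular, only finitely many of the spaces $\Delta_{g,n}$ are contractible, or even rationally acyclic.

Moreover, there are constants $c,C>0$ such that, whenever $n\ge2$ and $g+n$ is sufficiently large,
\[
c^{g+n}\sqrt{(g+n)!}\ \le\ b(g,n)\ \le\ C^{g+n}(g+n)!.
\]
For even $g$ the lower bound holds without the square root.
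\end{thm}

With five or more marked points there are no exceptions, and we can say where classes occur. Set $a(g)=g$ for $g\le3$, and $a(4k+j)=j+1$ for $k\ge1$ and $0\le j\le3$. Thus $a(g)\le4$.

\begin{thm}\label{thm:middle}
Let $g\ge0$ and $a=a(g)$.
\begin{enumerate}
\item If $n\ge5$, or if $n=4$ and $g\not\equiv2\pmod4$, then $\Gr^W_{2d}H^{d}(\cM_{g,n};\Q)\ne0$.
\item If $n\ge a+4$, then the $S_n$-representation $\Gr^W_{2d}H^{d}(\cM_{g,n};\Q)$ contains
\[
\Ind_{S_a\times S_{n-a}}^{S_n}\big(\Q\otimes H^{n-a-3}(\cM_{0,n-a};\Q)\big),
\]
where $S_a$ acts trivially on $\Q$. Its dimension is therefore at least $(n-2)!/24$ for all $g\ge 0$ and $n\ge8$.
\end{enumerate}
\end{thm}

These classes have Hodge type $(d,d)$. Hence, for every $g$ and every $n\ge5$, the stack $\overline{\cM}_{g,n}$ carries a nonzero top degree form with at most logarithmic poles along the boundary.

\begin{rmk}
Two questions are left open. We do not determine the finite list of pairs with $b(g,n)=0$, although all of them have $n\le4$. For odd $g$ we do not close the gap between the two bounds in Theorem~\ref{thm:growth}.
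\end{rmk}

\subsection{Relationship with earlier work}

Nonvanishing was previously known along several families of pairs $(g,n)$. In genus $0$ and $1$, the space $\Delta_{g,n}$ is a wedge of $(n-2)!$ and $(n-1)!/2$ top dimensional spheres, for $n\ge4$ and $n\ge3$ respectively \cite{RW96,CGP22}. Genus $2$ is studied in \cite{Cha22}. Computer calculations for small $g$ and $n$ appear in \cite{CGP22} and, in the language of hairy graphs, in \cite{KWZ17}. For $n=0$, Chan--Galatius--Payne proved that $b(g,0)$ grows at least exponentially \cite{CGP21}. Borinsky--Zagier obtained superexponential growth from the asymptotics of the Euler characteristic \cite{BZ24}. Theirs is the result closest to Theorem~\ref{thm:growth}.

For general $(g,n)$ the main tool has been the formula of Chan--Faber--Galatius--Payne for the equivariant Euler characteristic \cite{CFGP23}; see also \cite{STT18}. For $g\ge 2$ and $n>g+1$, it gives the ordinary Euler characteristic as $\pm(g+n-2)!\,B_g/g!$, where $B_g$ is a Bernoulli number. So the even genus case of Theorem~\ref{thm:growth} is known in that range, and the remaining even genus cases need only a routine estimate. For odd $g$ this expression is zero. In either parity, Euler characteristics do not locate classes in any particular degree.

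\subsection{The new ingredients}

To prove Theorem~\ref{thm:middle}, we evaluate trivalent graphs in an algebra of cyclic words. This is an odd counterpart of Bar-Natan's marked surface weight system \cite{BN95}. The algebra, its contraction operators and their realization by matrices with an odd trace go back to Barannikov \cite{Bar07,Bar19}. Keeping the empty word as a variable is familiar from Hamilton's work \cite{Ham10}. We also use the polygons with $4k+1$ sides, known as the loop classes of Kontsevich's graph complex \cite{Wil15}.

From these we build an operation that raises the genus by $4k$, adds a single marked point, and multiplies the weight by an explicit factor (Lemma~\ref{lem:insert}). This is what keeps the number of marked points bounded as the genus grows.

To prove Theorem~\ref{thm:growth}, we also need a bound for odd $g$ and $n<g$. There the Euler characteristic oscillates and may be small. We show that the traces of the identity and of a transposition are asymptotically the real part and a multiple of the imaginary part of one complex number (Proposition~\ref{prop:traces}). The modulus of that number does not oscillate, and it is bounded below in Appendix~\ref{app}.

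\section{Trivalent graphs and cyclic words}

\subsection{The top cells of $\Delta_{g,n}$}

A \emph{leg} of a graph is a half-edge that is not part of an edge. Legs count towards valence. An \emph{orientation} is an ordering of the edges up to even permutations. The \emph{genus} of a connected graph is its first Betti number.

\begin{defn}
Let $\cT_{g,n}$ be the rational vector space generated by isomorphism classes of oriented connected trivalent graphs of genus $g$, with legs labeled $1,\dots,n$, subject to the following relations.
\begin{itemize}
\item Reversing the orientation changes the sign.
\item A graph with a loop edge is zero.
\item (IHX) The three ways of splitting a $4$-valent vertex, in an otherwise trivalent oriented graph, add up to zero. The new edge is placed first in the ordering.
\end{itemize}
\end{defn}

\begin{lem}\label{lem:top}
For $d>0$ there is an isomorphism of $S_n$-representations $\cT_{g,n}\cong\Gr^W_{2d}H^d(\cM_{g,n};\Q)$.
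\end{lem}

\begin{proof}
The reduced cellular chain complex of $\Delta_{g,n}$ is generated by oriented stable vertex-weighted graphs, and its differential contracts edges \cite{CGP21,CGP22}. Rescale each dual generator by the order of the automorphism group of its graph. The coboundary then becomes the sum over one-edge expansions.

Graphs with $d$ edges are trivalent and have all weights zero. A graph with $d-1$ edges has one exceptional vertex, which is either $4$-valent of weight zero or univalent of weight one. Its coboundary is accordingly an IHX relation or a nonzero multiple of a graph with a loop. Thus $\cT_{g,n}=\widetilde H^{d-1}(\Delta_{g,n};\Q)$. Now use \eqref{eq:comparison} and the self-duality of $S_n$-representations.
\end{proof}

\begin{rmk}\label{rmk:cut}
Joining two legs into an edge, or attaching a new trivalent vertex to some legs, takes relations to relations. So if a graph is nonzero in $\cT_{g,n}$, then every connected graph obtained from it by cutting edges and deleting vertices is also nonzero.
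\end{rmk}

\subsection{Cyclic words}

We use an alphabet in which every letter has a parity. Letters are odd unless stated otherwise. Write $|U|$ for the parity of a word $U$, and put $[U,V]=UV-(-1)^{|U||V|}VU$.

\begin{defn}
Let $R$ be the supercommutative $\Q$-algebra generated by symbols $\cyc U$ of parity $|U|+1$, one for each word $U$, with the relations
\[
\cyc{UV}=(-1)^{|U||V|}\cyc{VU}.
\]
We extend $\cyc{\,\cdot\,}$ linearly. The empty word is allowed, and its symbol is denoted $\theta$. It is odd, so $\theta^2=0$.
\end{defn}

We only use monomials in which no letter is repeated. Let $a$ and $b$ be two odd letters of such a monomial. Define the odd operator $\iota_{ab}$ by
\begin{equation}\label{eq:iota}
\iota_{ab}\big(\cyc{aU}\cyc{bV}\,P\big)=\cyc{UV}\,P,\qquad
\iota_{ab}\big(\cyc{aUbV}\,P\big)=2\cyc U\cyc V\,P,
\end{equation}
where $P$ is the product of the remaining factors. Exchanging $(a,U)$ with $(b,V)$ multiplies both sides of the first rule by $(-1)^{|U||V|}$, and both sides of the second by $(-1)^{(|U|+1)(|V|+1)}$. Hence $\iota_{ab}=\iota_{ba}$. These operators preserve the ideal $(\theta)$.

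\subsection{Realization by matrices}

Let $\xi$ be an odd element with $\xi^2=1$, and let $\Lambda$ be a supercommutative $\C$-algebra. The graded tensor product $\Lambda\otimes\Mat_N(\C)[\xi]$ consists of elements $U=U_0+U_1\xi$, where $U_0$ and $U_1$ are matrices over $\Lambda$. Here $\xi$ anticommutes with odd scalars. Put $\cyc U=\tr U_1$. This is left $\Lambda$-linear and satisfies $\cyc{UV}=(-1)^{|U||V|}\cyc{VU}$.

Substitute for each odd letter $a$ a generic odd element
\[
c_a=\Psi_a+X_a\xi,
\]
where the entries of $\Psi_a$ are odd variables and those of $X_a$ are even variables. Substitute generic even elements for even letters. This defines the \emph{evaluation} homomorphism from $R$ to a polynomial superalgebra. It sends $\theta$ to zero.

Fix a finite set of letters, and consider the monomials that use each of them once and do not contain $\theta$, taken up to sign. For large $N$ their evaluations are linearly independent. Indeed, give each gap between cyclically consecutive letters of one monomial its own index, and substitute generic multiples of the corresponding matrix units. That monomial survives and all the others vanish.

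\begin{lem}\label{lem:matrix}
Evaluation takes $\iota_{ab}$ to the operator
\[
D_{ab}=\sum_{i,j}\left(\frac{\partial}{\partial X_{b,ji}}\frac{\partial}{\partial\Psi_{a,ij}}+\frac{\partial}{\partial\Psi_{b,ji}}\frac{\partial}{\partial X_{a,ij}}\right),
\]
where derivatives act from the left.
\end{lem}

\begin{proof}
We have $\cyc{c_aU}=\tr\big(\Psi_aU_1+(-1)^{|U|}X_aU_0\big)$. Therefore
\[
D_{ab}\big(\cyc{c_aU}\cyc{c_bV}\big)=\tr\big((-1)^{|V|}U_1V_0+U_0V_1\big)=\cyc{UV}.
\]
For the second rule, put $T=\sum_{i,j}E_{ij}UE_{ji}=\tr U_0+(\tr U_1)\xi$. Then
\[
D_{ab}\cyc{c_aUc_bV}=\big\langle\big(T\xi+(-1)^{|U|+1}\xi T\big)V\big\rangle=2(\tr U_1)\cyc V=2\cyc U\cyc V.\qedhere
\]
\end{proof}

\begin{lem}\label{lem:anti}
For distinct odd letters $a,b,a',b'$ we have $\iota_{ab}\iota_{a'b'}=-\iota_{a'b'}\iota_{ab}$ in $R$.
\end{lem}

\begin{proof}
It is enough to check this on a monomial without $\theta$. Insert a new even letter after each of its letters. No empty word is then created by either composite. So the identity can be tested after evaluation for large $N$, where it holds because $D_{ab}$ and $D_{a'b'}$ are odd operators with constant coefficients. Erasing the even letters is a homomorphism that commutes with \eqref{eq:iota}, and it gives the identity for the original monomial.
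\end{proof}

\subsection{The weight of a graph}

Regard the half-edges of a trivalent graph $G$ as odd letters. To a vertex with half-edges $a,b,c$ assign the even element
\[
\omega(a,b,c)=\cyc{abc}+\cyc{acb}=\cyc{a[b,c]},
\]
which is symmetric in $a,b,c$. If the edges of $G$ are $e_1,\dots,e_l$ in order, its \emph{weight} is
\[
w(G)=\iota_{e_1}\cdots\iota_{e_l}\prod_{v}\omega_v .
\]
By Lemma~\ref{lem:anti}, this is alternating in the ordering of the edges. In particular, we may perform the contractions in any order, up to an overall sign.

Two consequences of \eqref{eq:iota} will be used repeatedly. The first is
\begin{equation}\label{eq:single}
\iota_{ab}\big(\cyc a\,\omega(b,s,t)\big)=\cyc{st}+\cyc{ts}=0.
\end{equation}
The second is $\iota_{bb'}\big(\omega(a,s,b)\cyc{b'V}\big)=\cyc{a[s,V]}$. By induction, a path with $r$ vertices, end legs $a,b$ and side legs $s_1,\dots,s_r$ has weight
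\begin{equation}\label{eq:path}
\pm\cyc{a\,[s_1,[s_2,\dots,[s_r,b]\dots]]}.
\end{equation}

\begin{prop}\label{prop:weight}
For $n\ge3$, the weight defines an $S_n$-equivariant linear map $w\colon\cT_{g,n}\to R$. It is injective when $g=0$.
\end{prop}

\begin{proof}
Contracting a loop gives $\iota_{ab}\,\omega(a,b,s)=4\theta\cyc s$. The half-edge $s$ is joined to another vertex, so the weight vanishes by \eqref{eq:single}.

For the IHX relation, contract the new edge first. The three terms give
\[
\cyc{[s_1,s_2][s_3,s_4]}+\cyc{[s_1,s_3][s_2,s_4]}+\cyc{[s_1,s_4][s_2,s_3]}.
\]
Each of the six cyclic orders occurs twice here. The two occurrences differ by a rotation through an odd number of letters, so they cancel.

Finally, $\dim\cT_{0,n}=(n-2)!$ by \cite{RW96}. There are $(n-2)!$ paths with two fixed end legs $a,b$. In \eqref{eq:path}, the only word in which $a$ cyclically follows $b$ is $\cyc{as_1\cdots s_rb}$. So their weights are linearly independent.
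\end{proof}

\section{Proof of Theorem~\ref{thm:middle}}

The plan is to insert graphs with three legs into the edges of a tree. We first compute the weights of the graphs to be inserted.

\subsection{Polygons}

A polygon with one leg at each vertex is obtained by joining the two ends of a path. For the triangle $T$, with legs $y_1,y_2,y_3$, expanding \eqref{eq:path} and applying \eqref{eq:iota} gives
\begin{equation}\label{eq:triangle}
w(T)\equiv\pm4\big(\cyc{y_1}\cyc{y_2y_3}+\cyc{y_2}\cyc{y_3y_1}+\cyc{y_3}\cyc{y_1y_2}\big)\pmod\theta .
\end{equation}

Now let $m=4k+1$ with $k\ge1$. Fix an oriented $m$-gon with legs $s_1,\dots,s_m$, and let $L_m$ be the sum of its $m!$ relabelings.

\begin{lem}\label{lem:polygon}
We have $w(L_m)=\pm4\theta\,C_m$, where $C_m=\sum_{\pi\in S_m}\cyc{s_{\pi(1)}\cdots s_{\pi(m)}}$.
\end{lem}

\begin{proof}
For odd letters $b$ and $c$, write $\ad_c^m(b)=\sum_i\gamma_i\,c^ibc^{m-i}$. By \eqref{eq:path} and \eqref{eq:iota},
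\[
w(L_m)=\pm2\sum_{i=0}^m\gamma_i\sum_{\pi\in S_m}\cyc{s_{\pi(1)}\cdots s_{\pi(i)}}\cyc{s_{\pi(i+1)}\cdots s_{\pi(m)}}.
\]
If $0<i<m$, one of the two words is nonempty and of even length. Rotating it by one letter changes the sign, so the inner sum vanishes. The remaining coefficients are $\gamma_m=1$ and $\gamma_0=(-1)^{(m-1)/2}=1$.
\end{proof}

\subsection{A class of genus $4k$ with three legs}

Put $r=4k$. Join $r$ legs of $L_{r+1}$ to the side legs of a path with $r$ vertices. Call the remaining leg of the polygon $y_1$, and the end legs of the path $y_2$ and $y_3$. The result is a sum $Y_k$ of graphs of genus $4k$ with $12k$ edges.

\begin{prop}\label{prop:Y}
There are rational numbers $\alpha_1,\alpha_2,\alpha_3$, with $\alpha_2\ne0$, such that
\[
w(Y_k)=\theta\big(\alpha_1\cyc{y_1}\cyc{y_2y_3}+\alpha_2\cyc{y_2}\cyc{y_3y_1}+\alpha_3\cyc{y_3}\cyc{y_1y_2}\big).
\]
\end{prop}

\begin{proof}
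Let $a_1,\dots,a_r$ be the side legs of the path, let $P$ be its weight, and let $b_1,\dots,b_r$ be the matching legs of the polygon. By Lemma~\ref{lem:polygon}, $w(Y_k)=\pm4\theta Z$, where $Z$ is the part of
\[
\iota_{a_1b_1}\cdots\iota_{a_rb_r}(P\,C_{r+1})
\]
that does not contain $\theta$. The number of edges is even, so $Z$ is odd. The only odd monomials in $y_1,y_2,y_3$ without $\theta$ are the three displayed ones. It remains to prove that $\alpha_2\neq0$.

Evaluate with $N=2$ at
\[
y_1=\eta v,\qquad y_2=\xi,\qquad y_3=v\xi,
\]
where $\eta$ is an odd variable and $v=\operatorname{diag}(1,-1)$. Then $\cyc{y_1}=\cyc{y_3}=0$, so it suffices to show that the value of $Z$ is nonzero.

\emph{Reduction to a pairing of polynomials.} Let $z=A+B\xi$ be a generic even element, so that $A$ has even entries and $B$ has odd entries. Let $c=\Psi+X\xi$ be a generic odd element. Put
\[
p(A,B)=\cyc{y_2\ad_z^r(y_3)},\qquad q(X,\Psi)=\cyc{y_1c^r}.
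\]
Both are homogeneous of degree $r$.

Consider a function that is linear in $c_a$. Substituting $c_a=\varepsilon z$, with $\varepsilon$ an odd scalar, and differentiating in $\varepsilon$ applies the operator
\[
\sum_{i,j}\Big(A_{ij}\frac{\partial}{\partial\Psi_{a,ij}}+B_{ij}\frac{\partial}{\partial X_{a,ij}}\Big).
\]
This is $D_{ab}$, with $A_{ij}$ and $B_{ij}$ standing for $\partial/\partial X_{b,ji}$ and $\partial/\partial\Psi_{b,ji}$. By \eqref{eq:path}, doing this at every $a_i$ turns $P$ into $\pm p$. On the other hand, $C_{r+1}$ is $r+1$ times the multilinear part of $q(c_{b_1}+\dots+c_{b_r})$. By Lemma~\ref{lem:matrix} and the chain rule, the value of $Z$ is therefore
\begin{equation}\label{eq:pairing}
\pm(r+1)\,p(\partial)\,q,
\end{equation}
where $p(\partial)$ is obtained by setting $A_{ij}=\partial/\partial X_{ji}$ and $B_{ij}=\partial/\partial\Psi_{ji}$.

\emph{Reduction to traceless matrices.} The polynomial $p$ does not depend on the scalar part of $A$. The polynomial $q$ does not depend on the scalar part of $\Psi$, because $r$ is even and $(c+\lambda)^2=c^2$ for an odd scalar $\lambda$. Scalar and traceless matrices are orthogonal for the trace form. Hence monomials involving the scalar part of $X$ or of $B$ contribute nothing to \eqref{eq:pairing}, and we may take $A,B,X,\Psi$ all traceless. In particular $A^2$ and $X^2$ are scalars.

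\emph{The polynomial $p$.} We have $\ad_z(\xi)=2B$. For any odd element $\Psi'+X'\xi$,
\[
\ad_z(\Psi'+X'\xi)=\big([A,\Psi']+BX'+X'B\big)+\big([A,X']-B\Psi'-\Psi'B\big)\xi.
\]
The coefficient of $\xi$ on the right is traceless. If $X'$ is traceless, then $BX'+X'B$ is a scalar, since the matrices have size $2$. It follows that the part of $\ad_z^r(\xi)$ without $\xi$ is $2\ad_A^{r-1}(B)$ modulo scalars. Using the invariance of $\cyc{\,\cdot\,}$ and the identity $\ad_A^3=4A^2\ad_A$, we get
\[
p=\cyc{\ad_z^r(\xi)\,v\xi}=2^{r-1}f(A,B),\qquad\text{where } f(A,B)=(A^2)^{2k-1}\tr([v,A]B).
\]

\emph{The polynomial $q$.} Since $p$ is linear in $B$, only the part of $q$ that is linear in $\Psi$ matters. It equals
\[
\eta\sum_{i=0}^{r-1}(-1)^i\tr\big(vX^i\Psi X^{r-1-i}\big)=2k\,\eta\,(X^2)^{2k-1}\tr\big(v(\Psi X-X\Psi)\big)=-2k\,\eta\,f(X,\Psi).
\]

Thus \eqref{eq:pairing} is a nonzero multiple of $\eta\,f(\partial)f$. Take coordinates $x_i,\psi_i$ with respect to the Pauli matrices, which are orthogonal and of equal norm for the trace form. Then $f(X,\Psi)$ is a nonzero multiple of $h_1\psi_2-h_2\psi_1$, where $h_i=(x_1^2+x_2^2+x_3^2)^{2k-1}x_i$. So $f(\partial)f$ is a nonzero multiple of
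\[
h_1(\partial)h_1+h_2(\partial)h_2 .
\]
This number is positive, because $h(\partial)h=\sum_\mu\mu!\,h_\mu^2$ for a real homogeneous polynomial $h=\sum_\mu h_\mu x^\mu$.
\end{proof}

\subsection{Insertion into an edge}

Let $e$ be an edge of a trivalent graph $G$ that is not a loop, and let $K$ be $T$ or $Y_k$. Form $G\#K$ by cutting $e$ and joining its two halves to the legs $y_1$ and $y_3$ of $K$. The leg $y=y_2$ remains free. This operation adds one leg, and it raises the genus by $1$ or by $4k$.

\begin{lem}\label{lem:insert}
We have
\[
w(G\#T)\equiv\pm4\cyc y\,w(G)\pmod\theta,\qquad w(G\#Y_k)=\pm\alpha_2\,\theta\cyc y\,w(G).
\]
\end{lem}

\begin{proof}
Write the weights of the endpoints of $e$ as $\cyc{aU}$ and $\cyc{bV}$, where $a,b$ are the halves of $e$. Contract the edges of $K$ first, and then the two edges joining $K$ to these vertices. By \eqref{eq:single}, the terms of \eqref{eq:triangle} and of Proposition~\ref{prop:Y} that contain $\cyc{y_1}$ or $\cyc{y_3}$ give zero. The term $\cyc y\cyc{y_3y_1}$ gives
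\[
\pm\cyc y\cyc{UV}=\pm\cyc y\,\iota_e\big(\cyc{aU}\cyc{bV}\big).
\]
The remaining contractions are those of $G$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:middle}]
By Lemma~\ref{lem:top} we may work with $\cT_{g,n}$. Write $g=4k+j$ with $0\le j\le3$. Let $w'=w$ and $\epsilon=\theta$ if $k\ge1$. If $k=0$, let $w'$ be $w$ modulo $\theta$ and let $\epsilon=1$.

We start with (2). Let $I\subset\{1,\dots,n\}$ have $a$ elements, and let $G_0$ be a trivalent tree whose legs form the complement of $I$. It has an edge, since $n-a\ge4$. Insert $j$ triangles, and then insert $Y_k$ if $k\ge1$, labeling the new legs by $I$. This gives an element $G\in\cT_{g,n}$. By Lemma~\ref{lem:insert}, $w'(G)$ is a nonzero multiple of
\begin{equation}\label{eq:image}
\epsilon\prod_{y\in I}\cyc y\cdot w(G_0).
\end{equation}
The factors $\cyc y$ are even, and $w(G_0)$ is a combination of single words of length at least $4$. So the spans of the elements \eqref{eq:image} for different $I$ are independent. By Proposition~\ref{prop:weight}, their sum is the induction of $\Q\otimes\cT_{0,n-a}$ from $S_a\times S_{n-a}$ to $S_n$. It lies in the image of $w'$, so it occurs in $\cT_{g,n}$ by semisimplicity.

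The group $H^{n-a-3}(\cM_{0,n-a};\Q)$ is pure of top weight, so it is isomorphic to $\cT_{0,n-a}$. The dimension of the induced representation is
\[
\binom na(n-a-2)!=\frac{n!}{a!\,(n-a)(n-a-1)}\ge\frac{(n-2)!}{24}.
\]

We turn to (1). For $g=0$ it follows from (2), so let $g\ge1$. Apply the construction to a tree with four legs. The result is nonzero, so one of its summands is a nonzero graph in $\cT_{g,a+4}$. The two vertices of the tree still carry two legs each. Deleting one or both of them shows that $\cT_{g,a+3}$ and $\cT_{g,a+2}$ are nonzero, by Remark~\ref{rmk:cut}. Hence $\cT_{g,n}\ne0$ for all $n\ge a+2$.

This covers $n\ge4$ for $g\equiv0,1$, $n\ge5$ for $g\equiv2$, and $n\ge6$ for $g\equiv3\pmod 4$. It remains to treat $g=4k-1$ with $n=4,5$. By Proposition~\ref{prop:Y}, some summand of $Y_k$ is nonzero in $\cT_{4k,3}$. Deleting the vertex of the polygon that carries $y_1$ gives a nonzero graph in $\cT_{4k-1,4}$. Cutting an edge of the polygon instead gives a nonzero graph in $\cT_{4k-1,5}$.
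\end{proof}

\section{Proof of Theorem~\ref{thm:growth}}

Theorem~\ref{thm:middle} gives the square root bound when $n$ is at least about $g$. For smaller $n$ we use characters. All implied constants in this section are absolute.

\subsection{Two traces}

Let $g\ge2$ and $n\ge2$. Let $e(g,n)$ and $t(g,n)$ be the traces of the identity and of a transposition on the virtual representation $\sum_i(-1)^i\Gr^W_{2d}H^i(\cM_{g,n};\Q)$. Then
\begin{equation}\label{eq:tracebound}
b(g,n)\ge\max\big(|e(g,n)|,|t(g,n)|\big).
\end{equation}
Let $z_g$ be the sum over all $n\ge 0$ of the Frobenius characteristics of these virtual representations. Write $p_i$ for the power sums and $P_i=1+p_i$. Our two traces are the values of $\partial_{p_1}^nz_g$ and of $2\partial_{p_1}^{n-2}\partial_{p_2}z_g$ at $p_1=p_2=\dots=0$.

\begin{thm}[{\cite[Theorem 1.1]{CFGP23}}]\label{thm:cfgp}
For $g\ge2$,
\[
z_g=\sum\frac{(-1)^{k-r}(k-1)!\,B_r}{r!}\,m^{r-1}\prod_{\ell\mid(m,d_1,\dots,d_s)}\Big(1-\frac1{\ell^r}\Big)\frac1{P_m^k}\prod_{i=1}^s\frac{\mu(m/d_i)^{a_i}P_{d_i}^{a_i}}{a_i!}.
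\]
Here $\ell$ runs over primes, $\mu$ is the M\"obius function, and $B_1=-1/2$. The sum is over integers $k,m\ge1$ and $r,s\ge0$, proper divisors $d_1<\dots<d_s$ of $m$, and positive integers $a_1,\dots,a_s$ with
\[
a_1+\dots+a_s+r=k+1,\qquad a_1d_1+\dots+a_sd_s+g-1=km.
\]
\end{thm}

The two conditions imply
\begin{equation}\label{eq:RH}
g-1=m(r-1)+\sum_ia_i(m-d_i).
\end{equation}
There is a single term with $m=1$. It contributes nothing to $t(g,n)$, and its contribution to $e(g,n)$ is
\begin{equation}\label{eq:m1}
(-1)^{n+1}(g+n-2)!\,B_g/g!.
\end{equation}
When $m\ge2$, equation \eqref{eq:RH} shows that the exponent of $P_1$ lies between $0$ and $g+1$. So \eqref{eq:m1} equals $e(g,n)$ for $n>g+1$. We now estimate the other terms when $2\le n\le g+1$.

\begin{lem}\label{lem:m3}
For $2\le n\le g+1$, the terms with $m\ge3$ contribute at most $e^{O(g)}((g+n)!)^{1/3}$ in absolute value to each of $e(g,n)$ and $t(g,n)$.
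\end{lem}

\begin{proof}
We first claim that $km\le6g$. Since $d_i\le m/2$, we have $g-1\ge(k-1)m/2$, which suffices when $k\ge2$. If $k=1$, then $\sum a_id_i$ is a sum of at most two proper divisors of $m$ and is less than $m$. So it is at most $5m/6$, and $g-1\ge m/6$. This proves the claim.

A term is determined by $k$, $m$ and a partition of $km-g+1$. Hence there are $e^{O(g)}$ terms. The claim also gives $m^{k+1}\le e^{m(k+1)}=e^{O(g)}$.

Let $\nu\in\{n,n-2\}$ be the number of derivatives in $p_1$. If $\nu>0$, a term contributes only when $d_1=1$ and $a_1\ge\nu$, and differentiation replaces $a_1!$ by $(a_1-\nu)!$. A derivative in $p_2$ contributes a factor $O(g)$. Put $A=\sum a_i-\nu=k+1-r-\nu$. The product of the reciprocal factorials that come from the $a_i$ is now at most $m^A/A!$, by the multinomial theorem. Since $|B_r|\le r!$, the term contributes at most
\[
e^{O(g)}\frac{(k+1)!}{A!}\le e^{O(g)}(r+\nu)!.
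\]
Finally, \eqref{eq:RH} gives $g-1\ge m(r-1)+\nu(m-1)$. Therefore $r+\nu\le1+(g+n)/3$.
\end{proof}

The terms with $m=2$ are governed by the polynomials
\begin{equation}\label{eq:S}
S_M(x)=\sum_{0\le j\le M/2}\frac{(M-j)!}{(M-2j)!}\,x^j .
\end{equation}

\begin{lem}\label{lem:m2}
Let $2\le n\le g+1$, and put $M=g+n-3$ and $W=(i/\pi)^{2-n}S_M(i/\pi)$. The terms with $m=2$ contribute
\[
\re W+O(E)\ \text{ to } e(g,n),\qquad\frac2\pi\im W+O(E)\ \text{ to } t(g,n),
\]
where $E=(2\pi)^nS_M\big(1/(2\pi)\big)$.
\end{lem}

\begin{proof}
These terms have $k=g-r$, and their sum is
\[
-\frac12\sum_{0\le r\le(g+1)/2}\beta_r\,\frac{(g-r-1)!}{(g+1-2r)!}\,\frac{P_1^{g+1-2r}}{P_2^{g-r}}.
\]
Here $\beta_r=2^rB_r/r!$, with an extra factor $1-2^{-r}$ if $2r=g+1$. Write $u_j=(M-j)!/(M-2j)!$, and set $u_j=0$ for $2j>M$. Differentiating, we find that the two contributions are
\[
-\frac12\sum_{r\ge0}\beta_ru_{r+n-2}\qquad\text{and}\qquad\sum_{r\ge0}\beta_ru_{r+n-3}.
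\]

Put $x=i/\pi$. Euler's formula for the even zeta values says that $2^rB_r/r!=-2\zeta(r)\re(x^r)$ for $r\ge2$. Hence, for all $r\ge0$,
\[
\beta_r=-2\re(x^r)+O\big((2\pi)^{-r}\big).
\]
The errors add up to $O(E)$. So does the term $u_{-1}\le 1$, which occurs only when $n=2$.

We may then extend both sums to negative $r$, so that the index of $u$ starts at $0$. This also costs $O(E)$, because $\pi^{-r}\le(2\pi)^{-r}$ for $r<0$. The extended sums are $\re W$ and $-2\re(xW)=\frac2\pi\im W$.
\end{proof}

\begin{prop}\label{prop:traces}
As $g\to\infty$ through odd values, uniformly for $2\le n\le g-g^{2/3}$,
\[
e(g,n)+\frac{i\pi}2\,t(g,n)=(1+o(1))\,W,\qquad |W|=e^{O(g)}\sqrt{(g+n)!}.
\]
\end{prop}

\begin{proof}
By Lemmas~\ref{lem:upper} and~\ref{lem:lower},
\[
|W|=\pi^{n}(2\pi)^{-M/2}\sqrt{M!}\;e^{O(\sqrt g)},\qquad
E\le(2\pi)^n(4\pi)^{-M/2}\sqrt{M!}\;e^{O(\sqrt g)}.
\]
The first formula gives the stated size of $W$. Together they give $E/|W|\le2^{(n-g)/2}e^{O(\sqrt g)}$, which tends to zero in our range. The term \eqref{eq:m1} vanishes for odd $g$, and the terms with $m\ge3$ are $o(|W|)$ by Lemma~\ref{lem:m3}. Now apply Lemma~\ref{lem:m2}.
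\end{proof}

\subsection{Combining the estimates}

\begin{proof}[Proof of Theorem~\ref{thm:growth}]
We begin with the upper bound. Every cell of $\Delta_{g,n}$ is a face of the cell of a trivalent graph, and each such cell has at most $2^d$ faces. A trivalent graph is obtained from a plane trivalent tree with $2g+n$ legs by labeling $n$ of the legs and pairing the others. So the number of trivalent graphs is at most
\[
4^{2g+n}\frac{(2g+n)!}{2^gg!}\le8^{2g+n}(g+n)!.
\]

For the lower bounds, let $n\ge2$ and let $g+n$ be large. Suppose first that $g$ is even. For $g=0$ use Theorem~\ref{thm:middle}. For $g\ge2$ we have $|B_g|/g!\ge(2\pi)^{-g}$, so \eqref{eq:m1} has absolute value at least $(2\pi)^{-g}(g+n-2)!$. The other contributions to $e(g,n)$ vanish if $n>g+1$. If $n\le g+1$, they are at most $e^{O(g)}\sqrt{(g+n)!}$, by Lemmas~\ref{lem:m3}, \ref{lem:m2} and~\ref{lem:upper}. Thus $b(g,n)\ge c^{g+n}(g+n)!$ by \eqref{eq:tracebound}.

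Suppose next that $g$ is odd. If $n\le g-g^{2/3}$, the required bound follows from Proposition~\ref{prop:traces} and \eqref{eq:tracebound}. Otherwise $2n\ge(g+n)-(g+n)^{2/3}$. Theorem~\ref{thm:middle} and Stirling's formula then give
\[
b(g,n)\ge\frac{(n-2)!}{24}\ge c^{g+n}\sqrt{(g+n)!}.
\]

These bounds tend to infinity with $g+n$, so it remains to treat $n\le1$. By \cite{CGP21}, the dimension of the top weight part of $H^{4g-6}(\cM_g;\Q)$ grows at least exponentially. Hence $b(g,0)\to\infty$. For $g\ge2$, let $\rho\colon\cM_{g,1}\to\cM_g$ be the forgetful map and $\psi$ the cotangent line class. The morphism of mixed Hodge structures $x\mapsto\psi\cup\rho^*x$ raises weights by $2$, and it has the left inverse $\rho_*/(2g-2)$. Therefore $b(g,1)\ge b(g,0)$.
\end{proof}

\appendix

\section{Estimates for the polynomials $S_M$}\label{app}

The polynomials \eqref{eq:S} satisfy $S_0=S_1=1$ and
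\begin{equation}\label{eq:rec}
2S_M=S_{M-1}+Mx\,S_{M-2}+1\qquad(M\ge2).
\end{equation}
Indeed, for $1\le j\le M/2$ the coefficient of $x^j$ in $2S_M-S_{M-1}$ is $M\,(M-1-j)!/(M-2j)!$.

\begin{lem}\label{lem:upper}
For fixed $\lambda>0$ and all $|x|\le\lambda$, we have $|S_M(x)|\le(\lambda/2)^{M/2}\sqrt{M!}\;e^{O(\sqrt M)}$.
\end{lem}

\begin{proof}
The coefficients are positive, so we may take $x=\lambda$. Since $S_{M-1}(\lambda)\ge1$, the recursion gives $S_M\le S_{M-1}+(M\lambda/2)S_{M-2}$. Put $\rho_j=1+\sqrt{(j+1)\lambda/2}$. Then $(\rho_M-1)\rho_{M-1}\ge M\lambda/2$, so induction shows that $S_M\le\rho_1\cdots\rho_M$. This product has the stated size, because $\sum_{j\le M}j^{-1/2}=O(\sqrt M)$.
\end{proof}

\begin{lem}\label{lem:lower}
For large $M$ we have $|S_M(i/\pi)|\ge(2\pi)^{-M/2}\sqrt{M!}\;e^{-O(\sqrt M)}$.
\end{lem}

\begin{proof}
Write $s_M=S_M(i/\pi)$, and put
\[
q_M=s_M\overline{s_{M-1}},\qquad v_M=\re q_M+\im q_M.
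\]
Multiplying \eqref{eq:rec} by $\overline{s_{M-1}}$ gives
\[
2q_M=|s_{M-1}|^2+\overline{s_{M-1}}+\frac M\pi\,i\,\overline{q_{M-1}}.
\]
The map $q\mapsto i\overline q$ exchanges real and imaginary parts. Also $\alpha^2+\beta^2+\alpha-\beta\ge-\frac12$ for real $\alpha,\beta$. Hence $v_M\ge\frac M{2\pi}v_{M-1}-\frac14$. For $M\ge8$ we have $\frac M{2\pi}\ge\frac54$, and so
\[
v_M-1\ge\frac M{2\pi}\,(v_{M-1}-1).
\]

From $S_6=1+5x+12x^2+6x^3$ and $S_7=1+6x+20x^2+24x^3$ we find, to two decimal places,
\[
s_6=-0.22+1.40\,i,\qquad s_7=-1.03+1.14\,i.
\]
Thus $v_7>2$. It follows that $v_M\ge c_0\,M!\,(2\pi)^{-M}$ for some $c_0>0$ and all $M\ge7$. On the other hand, $v_M\le\sqrt2\,|s_M|\,|s_{M-1}|$. Bounding $|s_{M-1}|$ by Lemma~\ref{lem:upper}, with $\lambda=1/\pi$, completes the proof.
\end{proof}

\end{document}
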